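\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks, citecolor=blue, linkcolor=red]{hyperref}

\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The critical $p$-Laplace equation and cones]{On the critical $p$-Laplace equation in metric measure spaces with nonnegative Ricci curvature}
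\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the positive solutions of $\Delta_pu+f(u)=0$ on every $\RCD(0,N)$ space, for $1<p<N$, assuming only that $f$ is continuous and $f(t)/t^{p^*-1}$ is nonincreasing. If a nonconstant solution exists, then the space is a cone and the solution is an Aubin--Talenti bubble centered at a tip. Nothing is required of the energy or of the behavior at infinity. This extends recent theorems of Zhang and of He, Sun and Wang, gives new information already in $\RR^n$, and covers the Neumann problem in all convex domains. The main step is a gradient estimate, with a constant depending only on $N$ and $p$, which contains both the Cheng--Yau estimate and Schoen's Harnack inequality.
\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 35J92, 35B33, 35B53, 53C23}

\section{Introduction}

Let $1<p<N<\infty$ and $p^*=\frac{Np}{N-p}$. This paper concerns the positive solutions of the critical equation
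\begin{equation}\label{crit}
\Delta_pu+u^{p^*-1}=0
\end{equation}
and, more generally, of
\begin{equation}\label{eq}
\Delta_pu+f(u)=0,
\end{equation}
where $\Delta_pu=\diver(|\nabla u|^{p-2}\nabla u)$ and
\begin{equation}\label{F}
f:(0,\infty)\to\RR\ \text{ is continuous},\qquad t\mapsto t^{1-p^*}f(t)\ \text{ is nonincreasing}.
\end{equation}
In $\RR^n$, with $N=n$ and $d$ the Euclidean distance, equation \eqref{eq} with $f(t)=\kappa t^{p^*-1}$, $\kappa>0$, is solved by the Aubin--Talenti bubbles
\begin{equation}\label{bubble}
u(x)=\Big(\lambda_0+\lambda_1\,d(x,x_0)^{\frac p{p-1}}\Big)^{-\frac{N-p}p},\qquad \lambda_0,\lambda_1>0,\quad N\Big(\frac{N-p}{p-1}\Big)^{p-1}\lambda_0\lambda_1^{p-1}=\kappa .
\end{equation}
The same formula gives solutions on any $N$-dimensional cone with tip $x_0$. One is led to ask:

\medskip
{\em On a space with nonnegative Ricci curvature and dimension at most $N$, is every nonconstant positive solution of \eqref{eq}--\eqref{F} a bubble on a cone?}
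\medskip

For $p=2$ in $\RR^n$ the answer is due to Caffarelli, Gidas and Spruck \cite{CGS} for \eqref{crit}, and to Li and Zhang \cite{LZ} for the whole class \eqref{F}. Both proofs depend on the Kelvin transform. For $p\ne2$, finite energy solutions of \eqref{crit} were classified in \cite{DMMS,Vet1,Sci}. Catino, Monticelli and Roncoroni \cite{CMR} removed the energy assumption for $n=2$ and for $n=3$, $\frac32<p<2$, and replaced it by growth conditions in the other cases. The range of $p$ was enlarged by Ou \cite{Ou}, V\'etois \cite{Vet2} and Sun and Wang \cite{SW}, and other conditions at infinity were considered by Ciraolo and Gatti \cite{CG}. Zhang \cite{Zhang} then reached all $1<p<n$. His theorem applies to the nonlinearities in \eqref{F} for which $t^{1-p^*}f(t)$ lies between two positive constants. Le \cite{Le} proved the anisotropic version for the pure power.

On complete manifolds without boundary and with $\mathrm{Ric}\ge0$, after the partial results in \cite{FMM,CM,CMR,CFP,SW}, He, Sun and Wang \cite{HSW} have shown that \eqref{crit} has a positive solution only if the manifold is $\RR^n$. Subcritical powers were treated by Serrin and Zou \cite{SZ} in $\RR^n$, and in \cite{HSW0} on manifolds. Less is known in the presence of a boundary or of singular points. Finite energy solutions of the Neumann problem were classified in convex cones by Ciraolo, Figalli and Roncoroni \cite{CFR}, and on manifolds with convex boundary by Li \cite{Li}. Chen, Dai, Gui and Luo \cite{CDGL} carried over to convex cones the integral method of \cite{CMR,Ou} for solutions of possibly infinite energy.

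\medskip

We answer the question in the class of $\RCD(0,N)$ spaces $(M,d,\mm)$. It contains convex domains, weighted manifolds with convex boundary and nonnegative $N$-Bakry--\'Emery tensor, and all their measured Gromov--Hausdorff limits. We always assume that $\mm$ has full support and that $M$ is not a point. We say that $M$ is a \emph{cone with tip $x_0$} if
\begin{equation}\label{cone}
\mm(B_r(x_0))=r^N\,\mm(B_1(x_0))\qquad\text{for all }r>0 .
\end{equation}
By a theorem of De Philippis and Gigli \cite{DPG}, $M$ is then a metric measure cone with tip $x_0$ in the usual sense.

\begin{theorem}\label{t-main}
Let $(M,d,\mm)$ be an $\RCD(0,N)$ space, let $1<p<N$ and let $f$ satisfy \eqref{F}. If $u$ is a nonconstant positive weak solution of \eqref{eq} in $M$, then there are $x_0\in M$ and $\kappa>0$ such that
\begin{itemize}
\item[(i)] $M$ is a cone with tip $x_0$;
\item[(ii)] $u$ is given by \eqref{bubble};
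\item[(iii)] $f(t)=\kappa t^{p^*-1}$ for $0<t\le\max u$.
\end{itemize}
Conversely, if {\rm (i)--(iii)} hold, then $u$ is a solution.
\end{theorem}

No sign condition and no bound is imposed on $t^{1-p^*}f(t)$. For instance, there is no positive solution when $f(t)$ is $t^q$ or $t^{p^*-1}+t^q$ with $q<p^*-1$, or $t^{p^*-1}/\log(e+t)$. None of these belongs to the class in \cite{Zhang}. In $\RR^n$, Theorem \ref{t-main} extends the Liouville theorem of \cite{LZ}, for continuous $f$, to all $1<p<n$. The exponent in \eqref{F} is optimal, since $f(t)=t^q$ admits positive radial solutions in $\RR^n$ for every $q>p^*-1$ (see \cite{SZ}).

Two special cases are the following. They remove the energy assumption from the isotropic case of \cite{CFR} and from the Neumann rigidity theorem of \cite{Li}.

\begin{corollary}\label{c-convex}
Let $\Omega\subseteq\RR^n$ be open and convex, let $1<p<n=N$ and let $f$ satisfy \eqref{F}. If \eqref{eq} has a nonconstant positive weak solution $u$ on $\overline\Omega$ with homogeneous Neumann condition, then $\Omega$ is a cone with vertex at some $x_0\in\overline\Omega$, and $u$ is given by \eqref{bubble}.
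\end{corollary}

\begin{corollary}\label{c-man}
Let $M^n$ be a complete connected Riemannian manifold with smooth convex, possibly empty, boundary. Let $N\ge n$ and $\varphi\in C^\infty(M)$ satisfy
$$\mathrm{Ric}+\nabla^2\varphi-\tfrac1{N-n}\,d\varphi\otimes d\varphi\ge0,$$
where for $N=n$ this means that $\varphi$ is constant and $\mathrm{Ric}\geq0$. Let $1<p<N$ and let $f$ satisfy \eqref{F}. If
$$e^{\varphi}\diver(e^{-\varphi}|\nabla u|^{p-2}\nabla u)+f(u)=0$$
has a nonconstant positive weak solution with homogeneous Neumann condition, then $N=n$, $M$ is isometric to $\RR^n$ or to a half-space, and $u$ is given by \eqref{bubble}, with $x_0\in\partial M$ in the second case.
\end{corollary}

Theorem \ref{t-main} is deduced from a local estimate whose constant depends neither on the space nor on the nonlinearity.

\begin{theorem}\label{t-grad}
Let $(M,d,\mm)$ be an $\RCD(0,N)$ space, let $1<p<N$ and let $f\ge0$ satisfy \eqref{F}. Every positive weak solution of \eqref{eq} in $B_{3R}(x_0)$ satisfies
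\begin{equation}\label{grad}
|\nabla u|^p+uf(u)\le\frac{C(N,p)}{R^p}\bigg(\frac{u}{\inf_{B_R(x_0)}u}\bigg)^{\frac{p(p-1)}{N-p}}u^p\qquad\text{a.e. in }B_R(x_0).
\end{equation}
\end{theorem}

For a bubble centered at $x_0$ and large $R$, the two sides of \eqref{grad} are comparable throughout $B_R(x_0)$. The estimate bounds $|\nabla u|$ by $u^{\frac{N-1}{N-p}}$, which is the endpoint power left out in the gradient estimate of \cite{CMR}, and it involves no upper bound for $u$. For $f=0$, combined with the Harnack inequality, it is the Cheng--Yau estimate for $p$-harmonic functions \cite{WZ,SV}. If $f(t)\ge Lt^{p^*-1}$ with $L>0$, it gives
\begin{equation}\label{schoen}
\Big(\sup_{B_R(x_0)}u\Big)\Big(\inf_{B_R(x_0)}u\Big)^{p-1}\le C(N,p)\,L^{-\frac{N-p}p}R^{p-N}.
\end{equation}
This inequality of Schoen type was proved in \cite{Zhang} in $\RR^n$, for the class described above and with a constant depending on the individual function $f$, and in \cite{HSW} on manifolds for the pure power.

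\medskip

Let us describe the proof and its sources. The function $v=u^{-p/(N-p)}$, the tensor $E$ of Section \ref{s-pre} and the associated integral inequality go back to Obata for $p=2$, and to \cite{SZ,CFR,CMR,Ou} in general. The inequality says that a certain $P$-function is a subsolution of a degenerate linear equation. This point of view is taken in \cite{CFP,SW,Zhang,HSW}, and the correction of $P$ needed for a monotone coefficient appears in \cite{Zhang}. An upper bound for $P$ gives a Lipschitz bound for a function of $v$, a fact also used in \cite{HSW}. The selection of an almost maximum point is the usual one, see e.g. \cite{PQS}.

In \cite{Zhang,HSW} the inequality \eqref{schoen} is obtained by comparing the solution with a Euclidean profile up to a first contact. We use no model solution, no blow-up and no Pohozaev identity. The new ingredient is a dimension count. By the maximum principle, the set where $P$ is almost maximal meets every spherical shell around the selected point. On the other hand, the linear equation degenerates, on that set, only where a Lipschitz function $\ell$ is small, and a negative power of $\ell$ is $p$-superharmonic. The weak Harnack inequality then shows that the region where $\ell$ is small has, in a quantitative sense, dimension less than one, so it misses a whole shell (Lemma \ref{l-shell}). From a point of this shell we run a chain of uniformly elliptic Harnack inequalities in the direction in which $v$ increases. This forces $v$ to grow as fast as it does for a bubble, which is the content of \eqref{grad}.

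The argument never uses the continuity of $\nabla u$, which is not available on $\RCD$ spaces. The regularity that we need there is taken from the preprint \cite{SV} of Schulz and Violo (Theorem \ref{t-SV} below); in $\RR^n$ it is classical. Non-Euclidean norms do not define $\RCD$ spaces, so the anisotropic results of \cite{CFR,CDGL,Le} are not covered.

\medskip

Section \ref{s-pre} contains the integral inequality and three lemmas on $p$-superharmonic functions. Theorem \ref{t-grad} is proved in Section \ref{s-grad}, and Theorem \ref{t-main} with its corollaries in Section \ref{s-rig}. Appendix \ref{app} justifies the second order computations in the nonsmooth setting.

\section{Preliminaries}\label{s-pre}

From now on $(M,d,\mm)$ is an $\RCD(0,N)$ space, integrals are taken with respect to $\mm$, balls are open and $d_x=d(x,\cdot)$. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $N$ and $p$. We set
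$$p'=\frac p{p-1},\qquad a=\frac N{p'},\qquad\gamma=\frac{N-p}{p-1},\qquad k=\frac{p(N-1)}{N-p}=p+\frac p\gamma .$$

\subsection{Weak solutions and standard tools}

\begin{definition}\label{d-weak}
A positive weak solution of \eqref{eq} in an open set $\Omega\subseteq M$ is a positive function $u\in W^{1,p}_\loc(\Omega)\cap C(\Omega)$ such that
$$\int|\nabla u|^{p-2}\langle\nabla u,\nabla\psi\rangle=\int f(u)\psi\qquad\text{for all }\psi\in\Lip_c(\Omega).$$
\end{definition}

If $M$ is a closed convex domain or a manifold with boundary, test functions need not vanish on the boundary, so this is the weak form of the Neumann problem. Differential inequalities are meant in the same weak sense, and $z$ is called $p$-superharmonic if $\Delta_pz\le0$. We use the following known facts.

\begin{itemize}
\item[(A)] $M$ is proper and geodesic, and $r^{-N}\mm(B_r(x))$ is nonincreasing in $r$ \cite{Sturm}. A Sobolev function with $|\nabla z|\le L$ a.e. in an open set has a representative which is locally $L$-Lipschitz there \cite{AGS}.

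\item[(B)] $|\nabla d_x|=1$ a.e. and $\Delta d_x^2\le2N$. Hence $\diver(d_x^{1-N}\nabla d_x)\le0$ in $M\setminus\{x\}$ \cite{G15}.

\item[(C)] $M$ supports a scale invariant Poincar\'e inequality \cite{Raj}. Hence, by \cite{HK},
$$\Big(\fint_{B_r}|\phi|^{p^*}\Big)^{p/p^*}\le C\fint_{B_r}\big(r^p|\nabla\phi|^p+|\phi|^p\big)\qquad\text{for }\phi\in\Lip_c(B_r).$$

\item[(D)] Let $z\ge0$ in $B_{2r}$ be either $p$-superharmonic, or a $W^{1,2}_\loc$ solution of $\diver(\mathcal B\nabla z)\le0$, with $\mathcal B$ measurable, symmetric, bounded and uniformly positive definite. Then
$$\Big(\fint_{B_r}z^s\Big)^{1/s}\le C\essinf_{B_r}z,$$
where $s>0$ and $C$ depend only on $N$ and on $p$, respectively on $N$ and on the ellipticity constants. In particular the strong minimum principle holds. Positive $p$-harmonic functions satisfy the Harnack inequality, so those defined on all of $M$ are constant. See \cite{KS,KM} and \cite[Chapter 8]{BB}; in the linear case $z$ is a quasisuperminimizer. The ratio $2$ between the radii is allowed because $M$ is geodesic.
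\end{itemize}

Below, $H^{1,2}_C$ is the Sobolev space of vector fields of \cite{G18}, that is, the closure of the test vector fields for the norm $\|Y\|_{L^2}+\|\nabla Y\|_{L^2}$.

\begin{theorem}[{\cite[Theorems 1.1 and 1.4]{SV}}]\label{t-SV}
Let $1<p<\infty$ and let $z\in W^{1,p}_\loc(\Omega)$ satisfy $\Delta_pz\in L^\infty_\loc(\Omega)$. Then $z$ is locally Lipschitz in $\Omega$, the field $|\nabla z|^{p-2}\nabla z$ belongs to $H^{1,2}_{C,\loc}(\Omega)$, and $|\nabla z|^{p-1}\in W^{1,2}_\loc(\Omega)$.
\end{theorem}

By this theorem and (D), Definition \ref{d-weak} includes all nonnegative, nontrivial, locally bounded weak solutions of \eqref{crit} in $M$, the class considered in \cite{CMR}.

\subsection{The key integral estimate}

Let $f$ satisfy \eqref{F} and let $u$ be a positive weak solution in $\Omega$. Define
$$v=u^{-\frac p{N-p}},\qquad X=|\nabla v|^{p-2}\nabla v,\qquad b(t)=\Big(\frac p{N-p}\Big)^{p-1}t^{a+1}f\big(t^{-\frac{N-p}p}\big).$$
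The function $v$ is locally Lipschitz, and \eqref{F} says that $b$ is continuous and nondecreasing. Since $|\nabla u|^{p-2}\nabla u=-(\frac{N-p}p)^{p-1}v^{-a}X$, equation \eqref{eq} becomes
\begin{equation}\label{eqv}
D:=\diver X=\frac{a|\nabla v|^p+b(v)}v .
\end{equation}
The two terms on the right are positive constant multiples of $u^{-k}|\nabla u|^p$ and $u^{1-k}f(u)$. By Theorem \ref{t-SV}, $X\in H^{1,2}_{C,\loc}(\Omega)$. We regard $\nabla X$ as the endomorphism $Z\mapsto\nabla_ZX$, and we put
$$E=\nabla X-\frac DN\,\Id,\qquad A=\Id+(p-2)\frac{\nabla v\otimes\nabla v}{|\nabla v|^2},\qquad\cA=\frac{v^{2-N}|\nabla v|^{p-2}}{N(p-1)}\,A .$$
The last two are defined on $\{\nabla v\ne0\}$, where the eigenvalues of $A$ belong to $\{1,p-1\}$. We set $\cA=0$ on $\{\nabla v=0\}$.

For smooth data the next lemma follows from the symmetry of $\nabla^2v$ and from the Bochner formula. The general case is proved in Appendix \ref{app}.

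\begin{lemma}\label{l-calc}
The following statements hold in $\Omega$.
\begin{itemize}
\item[(i)] $|X|^2,|\nabla v|^p\in W^{1,2}_\loc$, with $\nabla|X|^2=2(\nabla X)^TX$ and $\nabla|\nabla v|^p=p'(\nabla X)^T\nabla v$.
\item[(ii)] $A^{-1}E$ is symmetric a.e. on $\{\nabla v\ne0\}$, and $\tr(E^2)\ge c|E|^2$ a.e.
\item[(iii)] For $0\le\psi\in\Lip_c(\Omega)$,
\begin{equation}\label{boch}
\int\psi\tr(E^2)\le\frac{N-1}N\int D\diver(\psi X)-\int\langle EX,\nabla\psi\rangle .
\end{equation}
\end{itemize}
\end{lemma}

Let $\beta$ be any primitive of $-b(t)/t^2$ on $(0,\infty)$, and define
$$P=\frac{a|\nabla v|^p}v+\beta(v),\qquad g(t)=\frac{b(t)}t-\beta(t),\qquad\text{so that}\quad D=P+g(v).$$
The function $g$ is continuous and nondecreasing. Indeed, for $t_1<t_2$,
\begin{equation}\label{gmon}
g(t_2)-g(t_1)=\frac{b(t_2)}{t_2}-\frac{b(t_1)}{t_1}+\int_{t_1}^{t_2}\frac{b(t)}{t^2}\,dt\ge\frac{b(t_2)-b(t_1)}{t_2}\ge0 .
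\end{equation}
We also note that, for every continuous nondecreasing function $\chi$,
\begin{equation}\label{mono}
\int\chi(v)\diver(\psi X)\le0\qquad\text{for all }0\le\psi\in\Lip_c(\Omega).
\end{equation}
For smooth $\chi$ the integral equals $-\int\chi'(v)|\nabla v|^p\psi$, and the general case follows by locally uniform approximation.

\begin{proposition}\label{p-key}
We have $P\in W^{1,2}_\loc(\Omega)\cap L^\infty_\loc(\Omega)$ and
\begin{equation}\label{dP}
\nabla P=\frac Nv\,E^T\nabla v,\qquad\cA\nabla P=v^{1-N}EX\qquad\text{a.e. in }\Omega.
\end{equation}
For every nonnegative $\phi\in W^{1,2}(M)$ with compact support in $\Omega$,
\begin{equation}\label{key}
c\int v^{1-N}|E|^2\phi\le-\int v^{1-N}\langle EX,\nabla\phi\rangle=-\int\langle\cA\nabla P,\nabla\phi\rangle .
\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{l-calc}(i) and \eqref{eqv} give $\nabla P=\frac Nv(\nabla X)^T\nabla v-\frac Dv\nabla v$, which is the first identity. Where $\nabla v\ne0$ we have $AE^T=EA$ and $A\nabla v=(p-1)\nabla v$, and the second identity follows. Where $\nabla v=0$ both of its sides vanish.

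Let $0\le\psi\in\Lip_c(\Omega)$. By \eqref{mono} with $\chi=g$, and by \eqref{dP},
$$\int D\diver(\psi X)\le\int P\diver(\psi X)=-N\int\frac\psi v\langle EX,\nabla v\rangle .$$
Thus \eqref{boch} yields
$$c\int\psi|E|^2\le-\int\Big\langle EX,\nabla\psi+(N-1)\frac\psi v\nabla v\Big\rangle .$$
The choice $\psi=v^{1-N}\phi$ proves \eqref{key} for Lipschitz $\phi$. Since $EX\in L^2_\loc$, the general case follows by density and Fatou's lemma.
\end{proof}

\begin{corollary}\label{c-max}
Let $0<r<r'<r''$, $B_{r''}(x)\subseteq\Omega$, $B_{r''}(x)\ne M$ and $K\in\RR$. If $P\le K$ a.e. on $\{r\le d_x\le r'\}$, then $P\le K$ a.e. in $B_r(x)$.
\end{corollary}

\begin{proof}
The function $\phi=(P-K)_+\mathbf 1_{B_r(x)}$ is the product of $(P-K)_+$ with a Lipschitz cutoff, so it is admissible in \eqref{key}. We get $\int_{\{\phi>0\}}\langle\cA\nabla P,\nabla P\rangle\le0$. Hence $\nabla\phi=0$ a.e. on $\{\nabla v\ne0\}$. The same is true on $\{\nabla v=0\}$, by the first identity in \eqref{dP}. So $\phi$ is constant on $M$, and it vanishes on the nonempty open set $\{r<d_x<r'\}$.
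\end{proof}

\subsection{Some a priori estimates}

The first lemma is the classical sharp form of the weak Harnack inequality. We recall the argument, because the range of exponents is essential for us.

\begin{lemma}\label{l-wh}
Let $z>0$ be locally Lipschitz and $p$-superharmonic in $B_{4r}$, and let $0<q<N/\gamma$. Then
$$\fint_{B_r}z^q\le C(N,p,q)\Big(\inf_{B_r}z\Big)^q,\qquad\fint_{B_r}|\nabla z|^{p-1}\le Cr^{1-p}\Big(\inf_{B_r}z\Big)^{p-1}.$$
\end{lemma}

\begin{proof}
For $0<\theta<p-1$ and a cutoff $\eta$, the test function $z^{\theta-p+1}\eta^p$ gives
\begin{equation}\label{cacc}
\int z^{\theta-p}|\nabla z|^p\eta^p\le C(p,\theta)\int z^\theta|\nabla\eta|^p .
\end{equation}
By (C), applied to $z^{\theta/p}\eta$, the $L^{\theta N/(N-p)}$ mean of $z$ on a ball is then controlled by its $L^\theta$ mean on a slightly larger ball. We start from (D) on $B_{2r}$. As $q\frac{N-p}N<p-1$, finitely many such steps prove the first inequality, even with the mean taken on $B_{3r/2}$. Next, by H\"older's inequality,
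$$\fint_{B_r}|\nabla z|^{p-1}\le\Big(\fint_{B_r}z^{\theta-p}|\nabla z|^p\Big)^{1/p'}\Big(\fint_{B_r}z^{(p-\theta)(p-1)}\Big)^{1/p}.$$
For $\theta$ close to $p-1$ we have $(p-\theta)(p-1)<N/\gamma$, and the second inequality follows from the first one and \eqref{cacc}.
\end{proof}

The second lemma is the dimension count mentioned in the Introduction.

\begin{lemma}\label{l-shell}
For every $\alpha>0$ there is $\tau=\tau(N,p,\alpha)\in(0,1)$ with the following property. Let $\ell>0$ be locally Lipschitz in $B_{8\rho}(x)$, and assume that
$$|\nabla\ell|\le1,\qquad\Delta_p(\ell^{-\gamma})\le0,\qquad\sup_{B_\rho(x)}\ell\ge\alpha\rho .$$
Then there is $r$ with $\rho\le r<r+\tau\rho<2\rho$ such that $\ell\ge\tau\rho$ on $\{r\le d_x\le r+\tau\rho\}$.
\end{lemma}

\begin{proof}
By scaling we take $\rho=1$. Let $q=N-\frac12$. Lemma \ref{l-wh}, with $z=\ell^{-\gamma}$ and exponent $q/\gamma$, gives
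$$\fint_{B_2(x)}\ell^{-q}\le C\alpha^{-q}.$$
Let $m$ be a positive integer and $\tau=\frac1{3m}$. Suppose that each of the shells
$$\{1+3j\tau\le d_x\le1+(3j+1)\tau\},\qquad j=0,\dots,m-1,$$
contains a point $y_j$ with $\ell(y_j)<\tau$. The balls $B_\tau(y_j)$ are disjoint and contained in $B_2(x)$. By (A), on each of them $\ell\le2\tau$, and each has measure at least $(\tau/4)^N\mm(B_2(x))$. Therefore
$$C\alpha^{-q}\ge\frac1{3\tau}\,(2\tau)^{-q}\Big(\frac\tau4\Big)^N=c\,\tau^{-1/2}.$$
This is false if $m$ is large in terms of $N,p,\alpha$.
\end{proof}

The third lemma concerns the quantities
$$V_x(r)=\sup_{B_r(x)}v,\qquad\mu_x(r)=\frac{V_x(r)^{p-1}}{r^p}.$$
Since $M$ is proper and geodesic, they are continuous in $r$, and $V_x(r)=\max_{\{d_x\le r\}}v$, as long as $\{d_x\le r\}\subset\Omega$.

\begin{lemma}\label{l-rad}
There is $C_0=C_0(N,p)\ge1$ with the following property. Let $f\ge0$ satisfy \eqref{F} and let $u$ be a positive weak solution in $B_R(x)\ne M$. Then, for $0<r\le r'\le R/2$,
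\begin{equation}\label{rad}
\mu_x(r')+\int_{V_x(r)}^{V_x(r')}\frac{b(t)}{t^2}\,dt+\frac{b(V_x(r'))}{V_x(r')}\le C_0\,\mu_x(r).
\end{equation}
\end{lemma}

\begin{proof}
Let $G=d_x^{-\gamma}$, $s_0=R^{-\gamma}$, and $y(s)=\min_{\{G\ge s\}}u$ for $s>s_0$. The function $y$ is positive, continuous and nondecreasing, and
$$\mu_x(s^{-1/\gamma})=\big(y(s)/s\big)^{p-k}.$$
We have $u\ge y(G)$, and by the minimum principle equality holds at some point of each sphere $\{G=s\}$. If $\Psi$ is $C^2$ and $\Psi'>0$, then (B) gives
\begin{equation}\label{barrier}
\Delta_p\Psi(G)=-\gamma^{p-1}\diver\big(\Psi'(G)^{p-1}d_x^{1-N}\nabla d_x\big)\ge\gamma^pG^k\big((\Psi')^{p-1}\big)'(G).
\end{equation}
In particular nondecreasing affine functions of $G$ are $p$-subharmonic. Comparing them with $u$ on annuli, as in Hadamard's three spheres theorem, we see that $y$ is concave. Let $y'$ be its right derivative. We claim that
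\begin{equation}\label{ode}
-\gamma^ps^k\big((y')^{p-1}\big)'(s)\ge f(y(s))\qquad\text{for a.e. }s>s_0 .
\end{equation}

If $y'(s)=0$, then $y$ is constant on $[s,\infty)$, so $u$ has the local minimum $y(s)$ at $x$. By (D), $u$ is constant near $x$, and hence $f(y(s))=0$. It remains to consider a point $s$ where $y'$ is positive and differentiable. Suppose that \eqref{ode} fails at $s$. Let $\Psi$ be the second order Taylor polynomial of $y$ at $s$, with its quadratic coefficient slightly decreased. There are $L<f(y(s))$ and a compact interval $I$ centered at $s$ such that
$$\Psi<y\ \text{ on }I\setminus\{s\},\qquad\Psi'(t)>0\ \text{ and }\ -\gamma^pt^k\big((\Psi')^{p-1}\big)'(t)\le L\ \text{ for }t\in I .$$
For small $\sigma>0$, the function $\phi=(\Psi(G)+\sigma-u)_+\mathbf 1_{\{G\in I\}}$ is Lipschitz, is not identically zero, and has compact support in $\{G\in\operatorname{int}I\}$. Where $\phi>0$ we have $y(G)\le u<\Psi(G)+\sigma$. Hence $f(u)>L$ there, if $I$ and then $\sigma$ are small enough. Testing \eqref{barrier} and \eqref{eq} with $\phi$, we obtain
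$$0\le\int\big\langle|\nabla\Psi(G)|^{p-2}\nabla\Psi(G)-|\nabla u|^{p-2}\nabla u,\nabla\phi\big\rangle\le\int(L-f(u))\phi<0 .$$
This contradiction proves \eqref{ode}.

Since $y$ is concave and positive, $y(s)\ge(s-s_0)y'(s)$, and $y(s)/(s-s_0)$ is nonincreasing. Therefore
\begin{equation}\label{conc}
\frac{y(s)}s\ge c\max\Big\{y'(s),\frac{y(t)}t\Big\}\qquad\text{for }(3R/4)^{-\gamma}\le s\le t .
\end{equation}
Put $s_1=(3r'/2)^{-\gamma}$, $s_2=(r')^{-\gamma}$, $s_3=r^{-\gamma}$ and $\lambda=y(s_3)/s_3$, so that $\mu_x(r)=\lambda^{p-k}$. As $k>p$, the bound for the first term in \eqref{rad} follows from \eqref{conc}. After a change of variables, the second term is a constant multiple of
\begin{align*}
\int_{s_2}^{s_3}f(y)y^{-k}y'\,ds&\le C\int_{s_2}^{s_3}\max\{y',\lambda\}^{-k}(y')^{p-1}(-y'')\,ds\\
&\le C\int_0^\infty\max\{t,\lambda\}^{-k}t^{p-1}\,dt=C\lambda^{p-k}.
\end{align*}
Here we used \eqref{ode}, \eqref{conc} and the monotonicity of $y'$. Finally, on $[s_1,s_2]$ we have $c\,y(s_2)\le y\le y(s_2)$, so that $f(y)\ge cf(y(s_2))$ by \eqref{F}. Integrating \eqref{ode} over this interval we find
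$$s_2^{1-k}f(y(s_2))\le Cy'(s_1)^{p-1}\le C\big(y(s_2)/s_2\big)^{p-1}.$$
Thus $y(s_2)^{1-k}f(y(s_2))\le C\mu_x(r')$, which bounds the third term.
\end{proof}

\section{A universal gradient estimate}\label{s-grad}

In this section $f\ge0$ satisfies \eqref{F}. Thus $b\ge0$, $D\ge0$ and $\beta$ is nonincreasing. By the remark after \eqref{eqv}, inequality \eqref{grad} is equivalent to
\begin{equation}\label{gradv}
D\le C\mu_{x_0}(R)\qquad\text{a.e. in }B_R(x_0).
\end{equation}
Our class of problems has two scalings. If $d$ is replaced by $d/\rho$ and $v$ by $\lambda v$, then \eqref{eqv} holds with $\lambda^p\rho^pb(t/\lambda)$ in place of $b(t)$. With the corresponding choice of $\beta$, the quantities $D$, $P$, $\beta(v)$, $g(v)$ and $\mu$ are all multiplied by $\lambda^{p-1}\rho^p$.

The next proposition says that, around a point where $P$ is almost maximal, the ratio between $\mu$ and $P$ cannot cross a certain small value.

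\begin{proposition}\label{p-gap}
There are $\eps,\delta\in(0,1)$ and $\Lambda\ge9$, depending only on $N$ and $p$, with the following property. Let $u$ be a positive weak solution in $B_{\Lambda\rho}(x)\ne M$, with $g(v)\le0$ in this ball and
\begin{equation}\label{hyp}
\mu_x(\Lambda\rho)\le C_0\mu_x(\rho),\qquad\beta(V_x(\rho))\le C_0\mu_x(\rho).
\end{equation}
If $K>0$ satisfies
$$P\le K\ \text{ a.e. in }B_{\Lambda\rho}(x),\qquad\esssup_{B_\rho(x)}P>(1-\delta)K,$$
then $\mu_x(\rho)\ne\eps K$.
\end{proposition}

\begin{proof}
{\em Step 0: the constants.} There is $c_1=c_1(N,p)\in(0,1)$ such that, for every $m>0$ and every ball $B_h(y)$ with closure in the domain of $u$,
\begin{equation}\label{rise}
\begin{gathered}
\text{if }\ a|\nabla v|^p\ge2^{-p'-1}m\ \text{ on at least half of }B_{h/4}(y)\text{ in measure,}\\
\text{then }\ V_y(h)\ge v(y)+c_1h\,m^{1/p}.
\end{gathered}
\end{equation}
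Indeed $\Delta_pv\ge0$, so we can apply the second inequality of Lemma \ref{l-wh} to $z=V_y(h)-v+\sigma$, with $r=h/4$, and let $\sigma\downarrow0$. We define
$$c_2=2^{-1/p}(2^{1/p'}-1)c_1,\qquad\eps=\frac{(c_2/3)^p}{2C_0},\qquad V_1=\eps^{\frac1{p-1}} .$$
Let $\tau$ be given by Lemma \ref{l-shell} for $\alpha=(V_1/2)^{1/p'}$, and put
$$\omega=\tfrac12\tau^{p'},\qquad h=\tfrac18\omega^{1/p'}.$$
We fix an integer $J$ with $Jh\ge3$ and $c_1Jh\,\omega^{1/p}\ge V_1$, and we set
$$\Lambda=3Jh,\qquad\xi=2^{-p'-1}\omega\Lambda^{-p'}.$$
All these numbers depend only on $N$ and $p$. The same will be true of $\delta$, which is chosen at the end of Step 2.

Assume by contradiction that $\mu_x(\rho)=\eps K$. By scaling we may take $\rho=K=1$, and we write $B_r=B_r(x)$. Then $V_x(1)=V_1$, and \eqref{hyp} gives
\begin{equation}\label{small}
\mu_x(\Lambda)\le\tfrac12(c_2/3)^p,\qquad v\le\Lambda^{p'}\ \text{ in }B_\Lambda,\qquad\beta(V_1)\le\tfrac12 .
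\end{equation}

\medskip
{\em Step 1: a shell on which the equation does not degenerate.} Let $\Phi(t)=t(1-\beta(t))$ and $w=\Phi(v)$. By the definition of $P$,
\begin{equation}\label{w}
a|\nabla v|^p=w-v(1-P)\le w\qquad\text{a.e. in }B_\Lambda .
\end{equation}
In particular $w\ge0$. The derivative
$$\Phi'(t)=\frac{\Phi(t)+b(t)}t=1+g(t)$$
is nondecreasing, and $0\le\Phi'\le1$ on the interval $v(B_\Lambda)$. From $\beta(v)\ge b(v)/v\ge0$ and \eqref{small} we also get
\begin{equation}\label{wv}
w\le v\ \text{ in }B_\Lambda,\qquad w\ge v/2\ \text{ where }v\ge V_1 .
\end{equation}
For $\sigma>0$ let $\ell_\sigma=(w+\sigma)^{1/p'}$. By \eqref{w},
$$|\nabla\ell_\sigma|^p\le\frac1{a(p')^p}=\frac1{N(p')^{p-1}}\le1 .$$
Moreover, by \eqref{eqv} and \eqref{w},
$$\diver\big((w+\sigma)^{-a}X\big)=\frac{(w+\sigma)^{-a}}v\Big(a|\nabla v|^p+b(v)-a|\nabla v|^p\,\frac{w+b(v)}{w+\sigma}\Big)\ge0 .$$
Let $0\le\phi\in\Lip_c(B_\Lambda)$. We use \eqref{mono} with $\chi=(\Phi')_+^{p-1}$ and $\psi=(w+\sigma)^{-a}\phi$. Together with the last inequality, it gives
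$$\int\Phi'(v)^{p-1}(w+\sigma)^{-a}\langle X,\nabla\phi\rangle\le0 .$$
This means that $\ell_\sigma^{-\gamma}=(w+\sigma)^{-\frac{N-p}p}$ is $p$-superharmonic in $B_\Lambda$. Also $\sup_{B_1}\ell_\sigma\ge\alpha$, by \eqref{wv}. Lemma \ref{l-shell}, applied to $\ell_\sigma$ with $\sigma=\omega$, provides a shell
\begin{equation}\label{shell}
\Sigma=\{r\le d_x\le r+\tau\},\quad1\le r<r+\tau<2,\qquad\text{on which}\quad w\ge\omega .
\end{equation}

\medskip
{\em Step 2: one link of the chain.} Define
$$\zeta=\min\{1-P,\xi\}\ge0,\qquad e(y)=\essinf_{B_h(y)}\zeta .$$
Let $y$ satisfy $B_{4h}(y)\subseteq B_\Lambda$ and $w(y)\ge\omega$, and let $y'$ be a maximum point of $v$ on $\{d_y\le h\}$. We claim that there is $H=H(N,p)\ge1$ such that, if $He(y)\le\xi$, then
\begin{equation}\label{link}
e(y')\le He(y),\qquad v(y')\ge v(y)+c_1h\,w(y)^{1/p},\qquad w(y')\ge w(y).
\end{equation}

Letting $\sigma\downarrow0$ in Step 1, we see that $w^{1/p'}$ is $1$-Lipschitz along curves in $B_\Lambda$. By the choice of $h$, we have $w\ge2^{-p'}w(y)$ in $B_{4h}(y)$. Hence, by \eqref{small}, \eqref{w}, \eqref{wv} and the choice of $\xi$,
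\begin{equation}\label{ell}
2^{-p'-1}\omega\le2^{-p'-1}w(y)\le a|\nabla v|^p\le v\le\Lambda^{p'}\qquad\text{a.e. on }U:=B_{4h}(y)\cap\{\zeta<\xi\}.
\end{equation}
Let $\mathcal B=\cA$ on $U$ and $\mathcal B=\Id$ elsewhere. By \eqref{ell}, the ellipticity constants of $\mathcal B$ depend only on $N$ and $p$.

Take $0\le\phi\in\Lip_c(B_{4h}(y))$ and $\chi_j(t)=\min\{1,j(t-1+\xi)_+\}$. We test \eqref{key} with $\phi\chi_j(P)$ and discard the term containing $\chi_j'$, which has the favorable sign. This gives $\int\chi_j(P)\langle\cA\nabla P,\nabla\phi\rangle\le0$. As $j\to\infty$ we obtain
$$\int\langle\mathcal B\nabla\zeta,\nabla\phi\rangle=-\int_U\langle\cA\nabla P,\nabla\phi\rangle\ge0 .$$
So (D) applies to $\zeta$, and for some $s=s(N,p)>0$ we have
$$\fint_{B_{2h}(y)}\zeta^s\le C\,e(y)^s .$$
The balls $B_h(y')$ and $B_{h/4}(y)$ lie in $B_{2h}(y)$, and by (A) they have measure at least $8^{-N}\mm(B_{2h}(y))$. Choose $H\ge1$ with $H^s\ge2\cdot8^NC$. Then $e(y')\le He(y)$. If $He(y)\le\xi$, Chebyshev's inequality shows that $U$ contains at least half of $B_{h/4}(y)$. The second inequality in \eqref{link} now follows from \eqref{ell} and from \eqref{rise} with $m=w(y)$. The third one holds because $\Phi$ is nondecreasing on $v(B_\Lambda)$. The claim is proved, and we fix
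$$\delta=\xi H^{-2J}.$$

\medskip
{\em Step 3: the chain.} Since $\esssup_{B_1}P>1-\delta$, Corollary \ref{c-max} shows that $P>1-\delta$ on a subset of $\Sigma$ of positive measure. Let $y_0$ be a density point of this subset. By \eqref{shell},
$$d_x(y_0)<2,\qquad w(y_0)\ge\omega,\qquad e(y_0)\le\delta .$$
Define $y_{j+1}=y_j'$ for $0\le j<2J$. By induction $d_x(y_j)<2+jh$, $w(y_j)\ge\omega$ and $e(y_j)\le H^j\delta$. Since $2+2Jh+4h<\Lambda$, Step 2 applies at each stage.

Write $v_j=v(y_j)$. The first $J$ links give $v_J\ge c_1Jh\,\omega^{1/p}\ge V_1$. For $J\le j<2J$ we then have $w(y_j)\ge v_j/2$ by \eqref{wv}, and so
$$v_{j+1}\ge v_j(1+t_j),\qquad t_j:=2^{-1/p}c_1h\,v_j^{-1/p'}.$$
Here $t_j\le1$, because $v_j\ge\omega$. By concavity, $(1+t)^{1/p'}\ge1+(2^{1/p'}-1)t$ on $[0,1]$. Therefore $v_{j+1}^{1/p'}\ge v_j^{1/p'}+c_2h$, and
$$\mu_x(\Lambda)\ge\frac{v_{2J}^{p-1}}{\Lambda^p}\ge\Big(\frac{c_2Jh}\Lambda\Big)^p=\Big(\frac{c_2}3\Big)^p .$$
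This contradicts \eqref{small}.
\end{proof}

\subsection{Proof of Theorem \ref{t-grad}}

If $B_{3R}(x_0)=M$, then $M$ is compact. The test functions $1$ and $u$ show that $f(u)=0$ and that $u$ is constant, so there is nothing to prove. In the other case it suffices to show the following: if $u$ is a solution in a ball $B_{5T}(o)\ne M$, then
\begin{equation}\label{loc}
D\le C\mu_o(T)\qquad\text{a.e. in }B_{T/2}(o).
\end{equation}
Indeed, for $o\in B_R(x_0)$ and $T=2R/5$, Lemma \ref{l-rad} gives $\mu_o(T)\le C\mu_{x_0}(3R/2)\le C\mu_{x_0}(R)$, and \eqref{gradv} follows by covering.

Let $V_*=V_o(T)$, and fix the additive constant in $\beta$ by requiring $g(V_*)=0$. In $B_T(o)$ we then have $g(v)\le0$, and hence $0\le D\le P$. Set
$$\Theta=\esssup_{B_T(o)}\,(T-d_o)^pP<\infty .$$
We will prove that $\Theta\le CV_*^{p-1}$, which implies \eqref{loc}. We may assume $\Theta>0$. Let $\eps,\delta,\Lambda$ be as in Proposition \ref{p-gap}, and define $\theta\in(0,1)$ by $(1-\theta)^p=1-\delta/2$. Choose a Lebesgue point $x\in B_T(o)$ of $P$ such that
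$$t^pP(x)\ge(1-\delta/2)\Theta,\qquad t:=T-d_o(x),$$
and put $K=\Theta t^{-p}/(1-\delta/2)$. Then
$$P\le K\ \text{ a.e. in }B_{\theta t}(x),\qquad\esssup_{B_\rho(x)}P\ge(1-\delta/2)^2K>(1-\delta)K\quad\text{for }0<\rho\le t .$$

Let us check \eqref{hyp} for $0<\rho\le\theta t/\Lambda$. We apply Lemma \ref{l-rad} in $B_{4T}(x)\subseteq B_{5T}(o)$. The first inequality is immediate. For the second one, let $V'=V_x(2T)\ge V_*$. Then $g(V')\ge0$, that is, $\beta(V')\le b(V')/V'$. Hence
$$\beta(V_x(\rho))\le\int_{V_x(\rho)}^{V'}\frac{b(s)}{s^2}\,ds+\frac{b(V')}{V'}\le C_0\mu_x(\rho).$$
By Proposition \ref{p-gap}, $\mu_x$ does not take the value $\eps K$ on $(0,\theta t/\Lambda]$. But $\mu_x$ is continuous and tends to $+\infty$ at $0$. Consequently
$$\eps K<\mu_x(\theta t/\Lambda)\le V_*^{p-1}\Big(\frac\Lambda{\theta t}\Big)^p,$$
and $\Theta\le Kt^p\le\eps^{-1}(\Lambda/\theta)^pV_*^{p-1}$. \qed

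\section{Rigidity without assumptions at infinity}\label{s-rig}

\subsection{Proof of Theorem \ref{t-main}}

Let $u$ be a nonconstant positive weak solution in $M$. We fix $o\in M$ and write $B_r=B_r(o)$. In this proof the constants may depend on $u$, $f$ and $M$, but not on $r$.

\medskip
{\em Step 1: reduction to $f\ge0$.} This is the Keller--Osserman argument. Suppose that $f(t_1)<0$ for some $t_1$, and put $q=p^*-1>p-1$. By \eqref{F}, $f(t)\le-ct^q$ for $t\ge t_1$. Let $z=(u-t_1)_+$, and take $m\ge1$ so large that $l:=\frac{p(m+q)}{q-p+1}>N$. Let $\eta$ be a cutoff equal to $1$ on $B_r$, supported in $B_{2r}$, with $|\nabla\eta|\le2/r$. The test function $z^m\eta^l$ and Young's inequality give
$$\int z^{m+q}\eta^l\le C\int z^{m+p-1}\eta^{l-p}|\nabla\eta|^p .$$
By H\"older's inequality and (A), $\int_{B_r}z^{m+q}\le C\int|\nabla\eta|^l\le Cr^{N-l}$ for $r\ge1$. Hence $u\le t_1$. Since $\{f<0\}$ is open, it follows that $f(u)\ge0$ everywhere. The function $f_+$ also satisfies \eqref{F}, and conclusion (iii) for $f_+$ implies (iii) for $f$. So we may assume $f\ge0$.

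As in the proof of Theorem \ref{t-grad}, $M$ is not compact, because $u$ is not constant. Therefore \eqref{rad} holds for all $0<r\le r'<\infty$.

\medskip
{\em Step 2: $E$ vanishes.} By \eqref{rad}, $\mu_o(r)\le C$ for $r\ge1$. Since $D>0$ on a set of positive measure, \eqref{gradv} gives $\mu_o(r)\ge c$ for large $r$. It also gives $D\le C$ a.e. in $M$. Thus
\begin{equation}\label{growth}
|\nabla v|^p\le Cv\ \text{ a.e. in }M,\qquad cr^{p'}\le V_o(r)\le Cr^{p'}\ \text{ for large }r .
\end{equation}
A suitable constant multiple $\ell$ of $v^{1/p'}$ therefore satisfies $|\nabla\ell|\le1$ and $\sup_{B_r}\ell\ge cr$. Moreover $\ell^{-\gamma}$ is a multiple of $u$, so it is $p$-superharmonic. By Lemma \ref{l-shell} there is $\tau>0$ such that, for every large $r$, the annulus $B_{2r}\setminus B_r$ contains a shell $\Sigma_r$ of width $\tau r$ on which $v\ge cr^{p'}$. By \eqref{growth}, $|X|\le Cr$ on $\Sigma_r$.

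Let $\eta$ be the function of $d_o$ which decreases linearly from $1$ to $0$ across $\Sigma_r$ and is constant on either side. From \eqref{key} with $\phi=\eta^2$ and Young's inequality we get
$$\int_{B_r}v^{1-N}|E|^2\le C\int_{\Sigma_r}v^{1-N}|X|^2|\nabla\eta|^2\le Cr^{N-(N-1)p'}=Cr^{-\gamma}.$$
Letting $r\to\infty$, we find $E=0$ a.e. By \eqref{dP}, $P$ is constant.

\medskip
{\em Step 3: the nonlinearity is critical.} Since $V_o(r)\to\infty$, \eqref{rad} allows us to choose
$$\beta(t)=\int_t^\infty\frac{b(s)}{s^2}\,ds .$$
The constant $P$ is then positive. After multiplying $v$ by a constant we may assume $P=1$. With $\Phi(t)=t(1-\beta(t))$ we have
$$a|\nabla v|^p=\Phi(v),\qquad D=1+g(v)\qquad\text{a.e. in }M .$$
Let $I=(\inf v,\infty)$, which is contained in the range of $v$. We claim that $\Phi>0$ on $I$. Otherwise $\beta(t)\ge1$ for some $t\in I$, and $\nabla v=0$ a.e. on $\{v\le t\}$, because $\beta$ is nonincreasing. Then $\min\{v,t\}$ is constant, which is false. Since $\nabla v=0$ a.e. on each level set, the claim implies that $\mm(\{v=t\})=0$ for all $t\in I$.

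For $0\le\psi\in\Lip_c(M)$ define
$$F_\psi(t)=\int_{\{v<t\}}\diver(\psi X).$$
This function is continuous on $I$ and has compact support in $(0,\infty)$. It is nonnegative, as one sees by approximating $-\mathbf 1_{(0,t)}$ with continuous nondecreasing functions in \eqref{mono}. Using \eqref{boch} with $E=0$, the identity $\int\diver(\psi X)=0$ and Fubini's theorem, we obtain
$$0\le\int D\diver(\psi X)=\int g(v)\diver(\psi X)=-\int_0^\infty F_\psi(t)\,dg(t).$$
Suppose that some $t\in I$ lies in the support of the nonnegative measure $dg$. Then $F_\psi(t)=0$ for every $\psi$, that is,
$$-\int_{\{v<t\}}\langle X,\nabla\psi\rangle=\int_{\{v<t\}}D\psi\ge0 .$$
So $(t-v)_+$ is $p$-superharmonic in $M$. It vanishes at some points and is positive at others, which contradicts the strong minimum principle. Hence $g$ is constant on $I$. By \eqref{gmon}, $b$ is equal to a constant $b_0$ on $I$. Then $\beta(t)=b_0/t$ and $g=0$ on the range of $v$, and we arrive at
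\begin{equation}\label{final}
a|X|^{p'}=a|\nabla v|^p=v-b_0,\qquad\diver X=1,\qquad\nabla X=\frac1N\,\Id .
\end{equation}

\medskip
{\em Step 4: the cone and the bubble.} If $v>b_0$ everywhere, then \eqref{final} gives $\diver((v-b_0)^{-a}X)=0$. So $(v-b_0)^{-\frac{N-p}p}$ is a nonconstant positive $p$-harmonic function on $M$, which is excluded by (D). Hence $v(x_0)=b_0$ for some $x_0$, and in particular $b_0=\min v>0$.

Let $\varrho=N\big((v-b_0)/a\big)^{1/p'}$, the continuous representative of $N|X|$. By Lemma \ref{l-calc}(i) and \eqref{final}, $\nabla\varrho^2=2NX$. Therefore
$$|\nabla\varrho^2|=2\varrho,\qquad\Delta\varrho^2=2N .$$
The first identity shows that $\sqrt{\varrho^2+\sigma}$ is $1$-Lipschitz for every $\sigma>0$, and so $\varrho\le d_{x_0}$. By the second identity and (B), the nonnegative function $d_{x_0}^2-\varrho^2$ is superharmonic. It vanishes at $x_0$, hence everywhere. Thus
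$$v=b_0+a\,(d_{x_0}/N)^{p'},\qquad\Delta d_{x_0}^2=2N .$$

It remains to relate the last equation to \eqref{cone}. For an arbitrary point $x_0$, (B) says that $\nu=2N\mm-\Delta d_{x_0}^2$ is a nonnegative Radon measure. Let $Q(t)=\int(t^2-d_{x_0}^2)_+$, so that $Q'(t)=2t\,\mm(B_t(x_0))$. Then
$$\int(t^2-d_{x_0}^2)_+\,d\nu=2NQ(t)-4\int_{B_t(x_0)}d_{x_0}^2=2\big((N+2)Q(t)-tQ'(t)\big).$$
Hence $\nu=0$ if and only if $Q$ is a multiple of $t^{N+2}$, that is, if and only if \eqref{cone} holds. This proves (i).

Finally, on a cone with tip $x_0$, the function $v=\lambda_0+\lambda_1d_{x_0}^{p'}$ has $X=\frac12(p'\lambda_1)^{p-1}\nabla d_{x_0}^2$. Since $\nu=0$, it solves \eqref{eqv} exactly when $b=N(p'\lambda_1)^{p-1}\lambda_0$ on $[\lambda_0,\infty)$. In terms of $u$ this means that $f(t)=N\gamma^{p-1}\lambda_0\lambda_1^{p-1}t^{p^*-1}$ on $(0,\max u]$. This gives (ii), (iii) and the converse statement. \qed

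\subsection{Proof of Corollaries \ref{c-convex} and \ref{c-man}}

The closure of an open convex set $\Omega\subseteq\RR^n$, with the Euclidean distance and the Lebesgue measure, is an $\RCD(0,n)$ space. Let $x_0$ be given by Theorem \ref{t-main}. By convexity, the sets $r^{-1}(\Omega-x_0)\cap B_1(0)$ decrease as $r$ increases. By \eqref{cone} they all have the same volume. Being open and convex, they coincide, and so $\Omega$ is a cone with vertex $x_0$.

In Corollary \ref{c-man}, the manifold with the measure $\mm=e^{-\varphi}\mathrm{vol}$ is an $\RCD(0,N)$ space (see \cite{Han20}). For small $r$ the measure of $B_r(x_0)$ is comparable to $r^n$, so \eqref{cone} forces $N=n$. By \cite{DPG}, $M$ is a metric cone with tip $x_0$, hence it is isometric to its tangent cone at $x_0$. This is $\RR^n$ if $x_0$ is an interior point, and a half-space if $x_0\in\partial M$. \qed

\appendix

\section{Nonsmooth setting}\label{app}

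We prove Lemma \ref{l-calc} using Gigli's calculus \cite[Sections 3.4--3.6]{G18}. Vector fields are identified with $1$-forms, and $\mathrm d$ is the exterior derivative. The space $H^{1,2}_H$ is the closure of the test vector fields for the norm $\|Y\|_{L^2}+\|\mathrm dY\|_{L^2}+\|\diver Y\|_{L^2}$. It embeds continuously in $H^{1,2}_C$, and it contains $\nabla z$ whenever $z\in W^{1,2}$ and $\Delta z\in L^2$. We need the following rules.
\begin{itemize}
\item If $Y\in H^{1,2}_C$, then $\mathrm dY(Z_1,Z_2)=\langle\nabla_{Z_1}Y,Z_2\rangle-\langle\nabla_{Z_2}Y,Z_1\rangle$, and $\nabla Y=0$ a.e. on $\{Y=0\}$.
\item If $Y\in H^{1,2}_C$ and $\theta\in W^{1,2}$ are bounded, then $\nabla|Y|^2=2(\nabla Y)^TY$, and $\theta Y\in H^{1,2}_C$ with the Leibniz rule.
\item If $\theta,z\in W^{1,2}$ are bounded and $z$ is Lipschitz, then $\mathrm d(\theta\,\mathrm dz)=\mathrm d\theta\wedge\mathrm dz$.
\end{itemize}
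The measure valued Ricci tensor is defined on test vector fields by
\begin{equation}\label{ric}
\mathbf{Ric}(Y,Y)=\tfrac12\mathbf\Delta|Y|^2+\big(\langle Y,\Delta_HY\rangle-|\nabla Y|^2\big)\mm ,
\end{equation}
where $\Delta_H$ is the Hodge Laplacian, and it extends continuously to $H^{1,2}_H$. Let $n$ be the local dimension of the tangent module. Han \cite{Han18} (see also \cite[Theorem 2.41]{GLN}) proved that on an $\RCD(0,N)$ space $n\le N$ and that, for all $Y\in H^{1,2}_H$,
\begin{equation}\label{han}
\mathbf{Ric}(Y,Y)\ge R_N(Y)\,\mm,\qquad R_N(Y):=\frac{(\tr\nabla Y-\diver Y)^2}{N-n}.
\end{equation}
Where $n=N$, one has $\tr\nabla Y=\diver Y$, and $R_N(Y)$ is defined to be $0$.

\subsection{Proof of Lemma \ref{l-calc}}

The field $X$ is locally bounded, and $|X|\in W^{1,2}_\loc$ by Theorem \ref{t-SV}. Since $|\nabla v|^p=|X|^{p'}$ and $\nabla v=|X|^{p'-2}X$, part (i) follows from the rules above and the chain rule.

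\medskip
For (ii), fix $\sigma>0$ and a Lipschitz function $\chi$ equal to $0$ on $[0,\sigma/2]$ and to $1$ on $[\sigma,\infty)$. The field
$$Y=\chi(|X|)\,|X|^{p'-2}X=\chi(|X|)\nabla v$$
belongs to $H^{1,2}_{C,\loc}$. By the second expression, $\mathrm dY=0$ a.e. on $\{|X|>\sigma\}$, so $\nabla Y$ is symmetric there. By the first expression, on the same set
$$\nabla Y=|X|^{p'-2}\Big(\Id+(p'-2)\frac{X\otimes X}{|X|^2}\Big)\nabla X=|X|^{p'-2}A^{-1}\nabla X .$$
As $\sigma$ is arbitrary, $S=A^{-1}E$ is symmetric a.e. on $\{X\ne0\}$. There $\tr(E^2)=|A^{1/2}SA^{1/2}|^2\ge c|E|^2$. On $\{X=0\}$ we have $E=-\frac DN\Id$ a.e., so that $\tr(E^2)=|E|^2$.

\medskip
For (iii), we first show that a field $Y\in H^{1,2}_C$ with $\diver Y\in L^2$ belongs to $H^{1,2}_H$. Take test vector fields $Y_j\to Y$ in $H^{1,2}_C$, and let $z_j\in W^{1,2}$ solve
$$z_j-\Delta z_j=\diver(Y_j-Y).$$
Then $\|z_j\|_{W^{1,2}}\le\|Y_j-Y\|_{L^2}\to0$. The fields $Z_j=Y_j+\nabla z_j$ belong to $H^{1,2}_H$ and converge to $Y$ in $L^2$. Moreover $\diver Z_j=\diver Y+z_j$ and $\mathrm dZ_j=\mathrm dY_j$ converge in $L^2$. So $(Z_j)$ is a Cauchy sequence in $H^{1,2}_H$, and $Y\in H^{1,2}_H$.

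Now let $Y$ be a test vector field and $0\le\psi\in\Lip_c(M)$. Integrating $\psi$ against \eqref{ric} we get
$$\int\psi\,d\mathbf{Ric}(Y,Y)=\int\Big(-\langle\nabla_{\nabla\psi}Y,Y\rangle+\langle\mathrm d(\psi Y),\mathrm dY\rangle+\diver Y\diver(\psi Y)-\psi|\nabla Y|^2\Big).$$
Pointwise we have
$$|\mathrm dY|^2=|\nabla Y|^2-\tr\big((\nabla Y)^2\big),\qquad\langle\mathrm d\psi\wedge Y,\mathrm dY\rangle=\langle\nabla_{\nabla\psi}Y,Y\rangle-\langle\nabla_YY,\nabla\psi\rangle .$$
Thus \eqref{han} gives
\begin{equation}\label{weakb}
\int\psi\Big(\tr\big((\nabla Y)^2\big)+R_N(Y)\Big)\le\int\Big(\diver Y\diver(\psi Y)-\langle\nabla_YY,\nabla\psi\rangle\Big).
\end{equation}
By continuity \eqref{weakb} holds for all $Y\in H^{1,2}_H$. If $\psi\in\Lip_c(\Omega)$, we may take $Y=\eta X$, where $\eta\in\Lip_c(\Omega)$ equals $1$ near the support of $\psi$. Hence \eqref{weakb} holds with $X$ in place of $Y$.

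Substituting $\nabla X=E+\frac DN\Id$, we find $\nabla_XX=EX+\frac DNX$ and
$$\tr\big((\nabla X)^2\big)+R_N(X)=\tr(E^2)+\frac{D^2}N+\frac{(\tr E)^2}{N-n}\ge\tr(E^2)+\frac{D^2}N ,$$
where the term containing $\tr E$ is absent if $n=N$. Since $\psi D^2+D\langle X,\nabla\psi\rangle=D\diver(\psi X)$, inequality \eqref{boch} follows. \qed

\end{document}
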